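\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bT}{\mathbf T}
\newcommand{\bC}{\mathbf C}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bU}{\mathbf U}
\newcommand{\bL}{\mathbf L}
\newcommand{\Aff}{\mathbf A}
\newcommand{\Pro}{\mathbf P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{A short exact sequence with a reductive target}
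\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $R$ be a semi-local domain, geometrically regular over a field or over a Dedekind domain, with fraction field $K$. Panin attached a short exact sequence to a smooth morphism from a reductive $R$-group scheme to a torus, assuming that $R$ contains a field. We extend this sequence to an arbitrary morphism between arbitrary reductive $R$-group schemes. The main step is to prove that every reductive $R$-group scheme has the same group of $\cR$-equivalence classes over $R$ and over $K$. No isotropy condition is imposed.
\end{abstract}

\section{Main results}

Reductive group schemes are understood as in \cite{SGA3}, so their fibres are connected. For such a group scheme $\bH$ we write $\bH^{sc}$ for the simply connected cover of its derived group.

We call a regular semi-local domain $R$ \emph{unramified} if it is flat, with geometrically regular fibres, over a ring $V$ which is a field or a Dedekind domain. Every regular semi-local domain containing a field is unramified. So are the semi-local rings of integral schemes smooth over a Dedekind domain, and the regular local rings of mixed characteristic $(0,p)$ with $p\notin\fm^2$.

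We use Manin's $\cR$-equivalence in the form given to it over rings by Gille and Stavrova \cite{GS1}.

\begin{defn}
Let $\bH$ be a reductive group scheme over a ring $S$. Let $\Sigma\subset S[\tau]$ be the set of polynomials whose values at $0$ and $1$ are units. Put
\[
\cR\bH(S)=\{y(1)\ :\ y\in\bH(S[\tau]_\Sigma),\ y(0)=1\},\qquad
\bH(S)/\cR=\bH(S)/\cR\bH(S).
\]
Let $\bH(S)^+$ be the image of $\cR\bH^{sc}(S)$ in $\bH(S)$.
\end{defn}

Both $\cR\bH(S)$ and $\bH(S)^+$ are normal subgroups of $\bH(S)$. If $\bH$ is a torus, then $\bH(S)^+=\{1\}$. If $S$ is a field and $\bH$ is isotropic and absolutely almost simple, then $\bH(S)^+$ is the usual elementary subgroup \cite[Th\'eor\`eme 7.2]{Gi2}.

\begin{thm}\label{main}
Let $R$ be an unramified regular semi-local domain with fraction field $K$. Let $\mu:\bG\to\bH$ be any morphism of reductive $R$-group schemes. For an $R$-algebra $S$ put
\[
\cF(S)=\bH(S)/[\bH(S)^+\cdot\mu(\bG(S))].
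\]
Then $\cF(R)\to\cF(K)$ is injective, and the sequence of pointed sets
\begin{equation}\label{seq}
\{1\}\to\cF(R)\to\cF(K)\to\bigoplus_{\fp}
\bH(K)/[\bH(R_\fp)\cdot\bH(K)^+\cdot\mu(\bG(K))]\to\{1\}
\end{equation}
is exact. The sum is over the height one primes of $R$, and each summand is an abelian quotient group of $\bH(K)$.
\end{thm}

When $\bH$ is a torus, $\mu$ is smooth and $R$ contains a field, this is the main theorem of Panin \cite[Theorem 1.1]{Pan2}. The essential novelty is that $\bH$ need not be commutative. Already for $\bG=\{1\}$ we obtain a Gersten resolution of the group $\bH(R)/\bH(R)^+$, which plays the role of a non-stable $K_1$. For example, if $\bH=\mathbf{GL}_1(A)$ with $A$ an Azumaya algebra, then the middle term is the whole of $K_1(A_K)$, including $SK_1(A_K)$; compare \cite{PSu}. Morphisms to tori do not detect the latter group.

The subgroups $\bH(S)^+$ cannot simply be omitted. If $\dim R\ge3$, there is a non-free reflexive $R$-module of rank two. It gives a family of classes in the sets $\mathbf{GL}_2(R_\fp)\backslash\mathbf{GL}_2(K)$, almost all trivial, which does not come from $\mathbf{GL}_2(K)$.

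Theorem \ref{main} is deduced from our second main result.

\begin{thm}\label{Req}
Let $R$ be an unramified regular semi-local domain with fraction field $K$. For every reductive $R$-group scheme $\bG$ the map
\[
\bG(R)/\cR\to\bG(K)/\cR
\]
is an isomorphism.
\end{thm}

Applying this to $R_\fq$, and using the description of $\bG(K)^+$ recalled above, we get the following.

\begin{cor}
For every prime $\fq$ of $R$ there is a unique homomorphism $\bG(K)/\cR\to\bG(k(\fq))/\cR$ compatible with the reduction of $R_\fq$-points. If $\bG_K$ is simply connected, absolutely almost simple and isotropic, then its Whitehead group $\bG(K)/\bG(K)^+$ is isomorphic to $\bG(R)/\cR$.
\end{cor}

The closest earlier work on Theorem \ref{Req} is by Gille and Stavrova. In \cite{GS1} they treat tori, and isotropic simply connected groups over henselian regular local rings containing a field. They also construct specialization maps over regular rings containing a field. Constant isotropic groups over discrete valuation rings containing a field are studied in \cite{GS2}. For groups defined over a field, the associated Nisnevich sheaf is studied in \cite{BHS}, and a lifting theorem for $\cR$-trivial elements is proved in \cite{Sa}.

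We use the Grothendieck--Serre conjecture for unramified rings, proved in \cite{FP}, \cite{Pan1}, \cite{Guo} and \cite{Liu}. For a torus $\bH$ it already gives the injectivity in Theorem \ref{main}. The idea of moving a bundle from a relative curve to the projective line, and of altering it along a divisor where the group becomes isotropic, comes from \cite{FP} and \cite{Pan1}. Section \ref{deform} is a bundle-theoretic version of the smoothing of combs, as used in \cite{Ko}.

It is natural to expect both theorems to hold for all regular semi-local domains. We do not prove this. Our argument needs the unramifiedness both in \cite{Liu} and in Lemma \ref{arc}.

Theorem \ref{Req} is proved in Section \ref{proofReq} and Theorem \ref{main} in Section \ref{proofmain}.

\section{Some recollections}

We collect the known results that will be used. Below, $\bG$ is a reductive group scheme over the ring in question, and a bundle means a principal right $\bG$-bundle.

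\begin{itemize}
\item[(F1)] Over an unramified regular semi-local domain, a generically trivial bundle is trivial \cite{FP,Pan1,Guo,Liu}.

\item[(F2)] If $A$ is semi-local, then the restrictions of a bundle on $\Pro^1_A$ to any two sections are isomorphic (\cite{PSt}, \cite[Theorem 3.5]{CF}).

\item[(F3)] Let $A$ be Noetherian and semi-local. Let $X$ be a smooth affine $A$-curve, and let $Z\subset X$ be an $A$-finite closed subscheme containing a section $\Delta$. Then there are an affine \'etale $X$-scheme $X'$, a lift of $\Delta$ to $X'$, and an \'etale $A$-morphism $X'\to\Aff^1_A$ with the following property. The scheme $Z'=Z\times_XX'$ is $A$-finite, it maps isomorphically onto a closed subscheme of $\Aff^1_A$, and it is the full preimage of that subscheme \cite[Lemmas 6.1 and 6.3]{Ce}.

\item[(F4)] Let $O$ be a complete discrete valuation ring with uniformizer $\pi$. Every element of $\bG(O[1/\pi])$ has the form $a\lambda(\pi)b$, where $a,b\in\bG(O)$ and $\lambda$ is a cocharacter of $\bG$ over $O$ (the Cartan decomposition; see \cite{AHH}). For split $\bG$ one can take $\lambda$ dominant, and then it is unique.

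\item[(F5)] Let $\bC$ be a torus over a regular semi-local domain $R$. The divisor map
$(\ord_\fp):\bC(K)\to\bigoplus_\fp X_*(\bC)(k(\fp))$
is surjective, with kernel $\bC(R)$. This follows from the triviality of generically trivial $\bC$-bundles \cite{CTS}; see \cite[Section 8]{Pan2}.

\item[(F6)] A generically trivial bundle on the affine line over a field is trivial (\cite{RR}, \cite{Gi1}).
\end{itemize}

We glue bundles along elementary Nisnevich squares without comment. We also glue along flat maps $S\to O$ of Noetherian rings with $S/F=O/F$ for some $F\in S$.

Write $x\sim x'$ if $x,x'\in\bG(S)$ have the same class in $\bG(S)/\cR$. Suppose that a morphism $y$ to $\bG$ is defined on an open subset of $\Pro^1_S$ containing two sections $\sigma_0,\sigma_1$. Then $y(\sigma_0)\sim y(\sigma_1)$, provided that $S$ is semi-local or that the sections are $0$ and $\infty$. Indeed, in both cases a product of elementary matrices moves $\sigma_0$ to $\sigma_1$, so some morphism $\Aff^1_S\to\Pro^1_S$ sends $0,1$ to $\sigma_0,\sigma_1$.

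\section{A factorization on a relative curve}

Let $A$ be a regular semi-local domain. Denote by $A\{s\}$ the henselization of $A[s]$ along $(s)$. It is a regular semi-local domain. Call $f\in A\{s\}$ \emph{primitive} if $f\notin\fm A\{s\}$ for every maximal ideal $\fm$ of $A$. Let $A\{s\}^\circ$ be the semi-local ring obtained by inverting all primitive elements.

A \emph{coordinate} is a generator $t$ of the ideal $(s)$ of $A\{s\}$. Let $A[t]_0$ be the semi-localization of $A[t]$ at the ideals $(\fm,t)$. The map $A[t]_0\to A\{s\}$ is faithfully flat and ind-\'etale. So a rational function of $t$ is regular at a point of $\Spec A[t]_0$ as soon as it is regular at some point of $\Spec A\{s\}$ above it.

\begin{thm}\label{fact}
Let $\bG$ be a reductive $A$-group scheme and $g\in\bG(A\{s\}^\circ)$. Then there are a coordinate $t$, an element $u\in\bG(A\{s\})$, and an $A$-morphism $r$ to $\bG$ from an open neighbourhood of the section $\infty$ in $\Pro^1_A$, such that
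\[
g=u\cdot r(t).
\]
\end{thm}

\begin{proof}
Since $A$ is normal and semi-local, $\bG$ splits over a finite \'etale cover $A'$. We may assume that $A'=A[y]/(p)$ with $p$ monic. For this it suffices to enlarge $A'$ so that its residue fields above the finite residue fields of $A$ have large degree; then all its closed fibres are monogenic.

The group $\bG(A\{s\}^\circ\otimes_AA')$ is generated by a split maximal torus and the root subgroups, because the ring is semi-local. Write
\begin{equation}\label{elem}
g=\theta\cdot x_{\alpha_1}(a_1)\cdots x_{\alpha_m}(a_m)
\end{equation}
with $\theta$ in the torus. Choose an affine \'etale neighbourhood $(X,\Delta)$ of the zero section of $\Aff^1_A$, with semi-local ring $O$ at the closed points of $\Delta$, and a primitive $f\in O$, so that $g\in\bG(O_f)$ and all the factors in \eqref{elem} are defined over $O_f\otimes_AA'$.

\medskip\noindent
{\it Claim 1.} There are a coordinate $t\in O$ and $F\in A[t]$ such that $FO=fO$ and $S/FS=O/FO$, where $S=A[t]_0$.

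After shrinking $X$, the scheme $\{s^2f=0\}$ is quasi-finite over $A$. By Zariski's main theorem it is open in a finite $A$-scheme $\Spec E$. Choose $\bar t\in E$ equal to $s$ on the closed subscheme $\Spec O/(s^2)$ and equal to $1$ at all closed points outside $\Delta$. Regard $E$ as an $A[t]$-algebra via $\bar t$.

The ring $E\otimes_{A[t]}S$ is a localization of $E$ and is finite over $S$. Hence its closed points are exactly those of $\Delta$, and it equals $O/(s^2f)$. Lift $\bar t$ to $t\in O$. Since $t\equiv s$ modulo $s^2$, it is a coordinate. The finite map $S\to O/fO$ is onto modulo $t$, hence onto. Let $J$ be its kernel. The rings $S$ and $O$ have the same $t$-adic completion, and in it $J$ and $f$ generate the same ideal. By faithful flatness $JO=fO$ and $J$ is invertible. So $J=FS$ with $F\in A[t]$, which proves Claim 1.

\medskip
By gluing we get a bundle $\cE$ over $S$, with a section $a$ over $S_F$ and a section $b$ over $O$, such that $a=bg$.

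\medskip\noindent
{\it Claim 2.} The bundle $\cE$ is trivial over $S'=S\otimes_AA'$.

Put $O'=O\otimes_AA'$. We have to show that $g\in\bG(O')\bG(S'_F)$. This set contains $\theta$, since $F$ has the same prime factors in the regular semi-local rings $S'$ and $O'$. It is also stable under right multiplication by $x_\alpha(c)$ for $c\in O'_F$. Indeed, let $\gamma\in\bG(S'_F)$ and let $z$ be a variable. For large $N$ we have $\gamma x_\alpha(F^Nz)\gamma^{-1}\in\bG(S'[z])$. Write $c=F^Nc_1+c_2$ with $c_1\in O'$ and $c_2\in S'_F$. Then
\[
\gamma x_\alpha(c)=\bigl(\gamma x_\alpha(F^Nc_1)\gamma^{-1}\bigr)\cdot\gamma x_\alpha(c_2)\in\bG(O')\bG(S'_F).
\]
Claim 2 now follows from \eqref{elem}.

\medskip
Spread out $\cE$, the section $a$ and the trivialization of Claim 2 to an open neighbourhood $\Omega\subset\Aff^1_A$ of the zero section. Its reduced complement $Y$ in $\Pro^1_A$ is $A$-finite. Since $F$ is primitive, the reduced closed subscheme
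\[
Z=Y\cup\{tF=0\}\subset\Pro^1_A
\]
is $A$-finite too. After removing finitely many closed points from $\Omega$, every closed point of $Z$ lies on $Y$ or on the zero section.

Choose a monic $p_0\in A[y]$ of the same degree as $p$, with invertible discriminant and with $p_0(0)=0$. Over an affine neighbourhood $U$ of $Z$ choose a monic polynomial restricting to $p$ on $Y$ and to $p_0$ on the zero section. After shrinking $U$, it defines a finite \'etale cover $X_1\to U$ to which the zero section lifts. Let $Y_1\subset Z_1$ be the preimages of $Y\subset Z$.

By construction $Y_1$ is an $A'$-scheme. Hence some open subset $N\subset X_1\otimes_AA'$ is a Nisnevich neighbourhood of $Y_1$ in $X_1$. The scheme $N-Y_1$ maps to $\Omega\otimes_AA'$, so $\cE$ is trivial on it. Gluing with the trivial bundle on $N$, we extend the pull-back of $\cE$ to the whole of $X_1$. The extension has the section $a$ outside the $A$-finite scheme $Z_1$.

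Apply (F3) to $X_1$ and $Z_1$, and translate so that the section goes to $0$. Gluing along $a$ with the trivial bundle, we get a bundle $\cE'$ on $\Pro^1_A$ on which $a$ is a section near $\infty$. All the curves used have the same henselization $A\{s\}$ along their sections. So the coordinate of this last projective line, which we again call $t$, is a coordinate of $A\{s\}$. Over $A\{s\}$ the pair $(\cE',a)$ becomes $(\cE,a)$.

Let $A_1$ be the semi-local ring of $\Pro^1_A$ at the closed points of the sections $0$ and $\infty$. Apply (F2) over $A_1$ to the tautological section and to $\infty$. It shows that $\cE'$ has a section $e$ over $A_1$. Define $r$ and $u$ by $a=er$ and $e=bu$. Then $r$ is regular near $\infty$, $u\in\bG(A\{s\})$, and $g=ur$.
\end{proof}

\section{Horizontal denominators}

Let $R$ be an unramified regular semi-local domain, and fix a base $V$ as in the definition. For a maximal ideal $\fm$ of $R$, the ring $R_\fm\otimes_Vk(\fm\cap V)$ is regular local. Let $\fq_\fm$ be the kernel of the map from $R$ to it. It is a prime of height at most one. Call $f\in R$ \emph{horizontal} if it lies in none of the $\fq_\fm$. Let $R^\flat$ be the localization of $R$ at the horizontal elements. This is a semi-local principal ideal domain, and $R^\flat=K$ if $V$ is a field.

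By Popescu's theorem $R$ is a filtered colimit of smooth $V$-algebras. So any finite collection of finitely presented data over $R$ is defined over a smooth $V$-algebra $S$ equipped with a map $\varphi:S\to R$.

\begin{lem}\label{arc}
Let $\varphi:S\to R$ be as above, let $\bG$ be a reductive $S$-group scheme, and let $f\in S$ have horizontal image. Then there is a $V$-algebra map $q:S\to R\{s\}$ such that $q\equiv\varphi$ modulo $s$ and $q(f)$ is primitive. Moreover, there is an isomorphism $q^*\bG\cong(\varphi^*\bG)_{R\{s\}}$ which is the identity modulo $s$.
\end{lem}

\begin{proof}
The map $\varphi$ is a section of the smooth $R$-scheme $\Spec(S\otimes_VR)$. Its conormal module is free, so there are \'etale coordinates $s_1,\dots,s_d$ along the section which vanish on it. For positive integers $n_i$, the assignment $s_i\mapsto s^{n_i}$ extends uniquely to an $R$-algebra map $S\otimes_VR\to R\{s\}$ lifting the section. Let $q$ be its restriction to $S$.

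For each $\fm$, the Taylor series of $f$ in $k(\fm)[[s_1,\dots,s_d]]$ is non-zero. Indeed, this ring is faithfully flat over the local ring of $S\otimes_Vk(\fm\cap V)$ at $\varphi^{-1}(\fm)$, where $f\ne0$ by horizontality. Each of these series has only finitely many monomials which are minimal for divisibility. Choose the $n_i$ so that distinct minimal monomials get distinct weights. Then $q(f)$ is primitive.

Over the normal ring $R\{s\}$, the scheme of isomorphisms between the two groups is a disjoint union of smooth affine schemes \cite[Exp.~XXIV]{SGA3}. So its identity section modulo $s$ lifts, by the henselian property.
\end{proof}

When $x$ is one of the data descended to $S$, we write $\tilde x$ for its pull-back by $q$, transported by this isomorphism. Thus $\tilde x$ restricts to $x$ at $s=0$.

\begin{prop}\label{rel}
Let $\bG$ be a reductive $R$-group scheme.
\begin{itemize}
\item[\rm(a)] If $f\in R$ is horizontal, then $\bG(R_f)=\bG(R)\cdot\cR\bG(R_f)$.
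\item[\rm(b)] One has $\bG(R)\cap\cR\bG(R^\flat)=\cR\bG(R)$.
\end{itemize}
In particular, $\bG(R)/\cR\to\bG(R^\flat)/\cR$ is an isomorphism.
\end{prop}

\begin{proof}
(a) Let $g\in\bG(R_f)$. Lemma \ref{arc} gives $\tilde g\in\bG(R\{s\}[1/\tilde f])$ with $\tilde f$ primitive. Write $\tilde g=u\,r(t)$ as in Theorem \ref{fact}. Then $r=u^{-1}\tilde g$ is regular at all points of the zero section where $f\ne0$. So over $R_f$ we have $g=u(0)r(0)\sim u(0)r(\infty)$, and the last element lies in $\bG(R)$.

(b) Let $x\in\bG(R)\cap\cR\bG(R^\flat)$. There are $P\in R[\tau]$ with $P(0)P(1)$ horizontal, and $y\in\bG(R[\tau]_P)$ with $y(0)=1$ and $y(1)=x$. Apply Lemma \ref{arc} to $P(0)P(1)$, descending $x$, $y$, $P$ and these two equalities.

The ring $A=R[\tau]_\Sigma$ is a regular semi-local domain with maximal ideals $(\fm,\tau)$ and $(\fm,\tau-1)$. So $\tilde P$ is primitive in $A\{s\}$. Theorem \ref{fact} over $A$ gives $\tilde y=u\,r(t)$.

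For $i=0,1$, let the subscript $i$ denote the restriction to $\tau=i$. Both $\tilde y_0=1$ and $\tilde y_1=\tilde x$ lie in $\bG(R\{s\})$. Hence $r_i=u_i^{-1}\tilde y_i$ is regular along the whole zero section of $\Pro^1_R$. Therefore
\[
y(i)=u_i(0)r_i(0)\sim u_i(0)r_i(\infty)\quad\text{in }\bG(R).
\]
The two right-hand sides are the values at $\tau=0,1$ of $u(0)r(\infty)\in\bG(A)$. Thus $x\sim1$ over $R$.
\end{proof}

This already proves Theorem \ref{Req} for rings containing a field. In mixed characteristic it remains to treat the ring $R^\flat$.

\section{Deforming a rational curve}\label{deform}

In this section $V$ is a semi-local principal ideal domain, not a field, whose residue fields are infinite. Let $K$ be its fraction field and $\pi$ a generator of its Jacobson radical. Let $\bG$ be a reductive $V$-group scheme with Lie algebra $\fg$. Denote by $W$ the semi-localization of $V[[s]]$ at the minimal primes over $\pi$.

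\begin{prop}\label{lift}
Let $x\in\bG(V)\cap\cR\bG(K)$. Then $x$ is the value at $s=0$ of an element of $\bG(V[[s]])\cap\cR\bG(W)$.
\end{prop}

Fix a connected Galois \'etale cover $V'/V$ with group $\Gamma$ which splits $\bG$. Fix a split maximal torus $\bT\subset\bG_{V'}$ and a Borel subgroup containing it. Any two such pairs are conjugate under $\bG(V')$. This gives the usual action of $\Gamma$ on the dominant cocharacters of $\bT$.

\begin{lem}\label{stab}
Let $O'\to O$ be a surjection of local $V'$-algebras with nilpotent kernel. Let $\theta=\prod\lambda(z_\lambda)$ be a finite product, where the $\lambda$ are dominant and the $z_\lambda\in O'$ are non-zero-divisors in both $O'$ and $O$. Put
\[
\cK(O)=\{k\in\bG(O):\theta k\theta^{-1}\in\bG(O)\},
\]
and define $\cK(O')$ likewise. Then $\cK(O')\to\cK(O)$ is surjective.
\end{lem}

\begin{proof}
We may discard the $z_\lambda$ which are units. Let $\bL\bU^\pm$ be the opposite parabolic subgroups defined by the sum of the remaining $\lambda$. Then $\theta$ centralizes $\bL$, and $\alpha(\theta)$ lies in the maximal ideal $\fm$ of $O$ for every root $\alpha$ of $\bU^+$.

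Let $m$ be the dimension of $\bU^+$. A basis of $\fg_{V'}$ made of weight vectors gives one of $\bigwedge^m\fg_{V'}$. Let $v$ be the basis vector spanning $\bigwedge^m\operatorname{Lie}\bU^+$, let $\omega$ be its weight, and let $\ell$ be the corresponding coordinate function. By the Bruhat decomposition, the open cell $\bU^-\bL\bU^+$ is the locus of those $k$ for which $\ell(kv)$ is invertible.

Let $k\in\cK(O)$ and $k'=\theta k\theta^{-1}$. Let $v'\ne v$ be another basis vector, of weight $\chi$. Then $\omega-\chi$ is a non-empty sum of differences $\alpha-\beta$, where $\alpha$ is a root of $\bU^+$ and $\beta$ is a weight of $\operatorname{Lie}(\bL\bU^-)$. Hence
\[
\ell(k'v')=(\omega-\chi)(\theta)\,\ell(kv')\in\fm.
\]
As $k'$ acts invertibly, $\ell(k'v)=\ell(kv)$ is a unit. So $k$ and $k'$ both lie in the open cell. Write $k=u^-lu^+$. By the uniqueness of this decomposition, $u'=\theta u^-\theta^{-1}$ lies in $\bU^-(O)$. Lift $u',l,u^+$ to $O'$. For these lifts, the product $(\theta^{-1}u'\theta)\,l\,u^+$ lies in $\cK(O')$ and maps to $k$.
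\end{proof}

\begin{proof}[Proof of Proposition \ref{lift}]
Choose $y\in\bG(K[\tau]_\Sigma)$ with $y(0)=1$ and $y(1)=x$. We resolve $y$ on a model of $\Pro^1_K$, and then deform the model together with $y$.

\medskip\noindent
{\it Step 1: a good model.}
Let $\overline{\bG}$ be the wonderful compactification of the split adjoint group $\bG^{ad}_{V'}$ (\cite[Section 6.1]{BK}, \cite{Li}). It is projective. It contains an open cell $\bU^+\times\Aff^r\times\bU^-$, where now $\bU^\pm$ are the maximal unipotent subgroups and $\bT^{ad}$ is embedded in $\Aff^r$ by the simple roots. Each orbit is fibred over a product of two flag varieties, with an adjoint Levi subgroup as fibre. Therefore any point of $\overline{\bG}$ with values in a field can be moved into the cell by left and right multiplication by root elements over that field.

There is a sequence of blow-ups at closed points $\cX\to\Pro^1_V$ with the following two properties.
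\begin{itemize}
\item[(i)] The map $y$ is regular along the closures $\sigma_0,\sigma_1\subset\cX$ of $\tau=0,1$.
\item[(ii)] The map $y$ induces a morphism from $\cX'=\cX\otimes_VV'$ to $\overline{\bG}$.
\end{itemize}
For (i), blow up repeatedly the closed points of the two sections: for large $N$ the map $y(i+\pi^N\tau')$ is regular along $\tau'=0$. For (ii), principalize the product of the $\Gamma$-conjugates of the base ideal. Note that $H^1(\cX,\cO)=0$, and that $H^2$ vanishes for all coherent sheaves on $\cX$.

Let $O$ be the semi-local ring of $\cX'$ at finitely many closed points. Root elements lift from the residue fields to $O$. So (ii) gives
\begin{equation}\label{cartan}
y=a\,\theta\,b,\qquad a,b\in\bG(O),
\end{equation}
where $\theta$ is a point of $\bT$ over the function field and $\alpha(\theta)\in O$ for all positive roots $\alpha$. Thus the order of $\theta$ along any prime divisor is a dominant cocharacter. By (F4) it depends only on $y$ and on the divisor.

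Let $\Xi$ be the finite set of non-zero cocharacters arising in this way on $\cX'$. For $\lambda\in\Xi$, let $E_\lambda$ be the sum of the prime divisors with order $\lambda$. Then $\gamma E_\lambda=E_{\gamma\lambda}$ for $\gamma\in\Gamma$. In \eqref{cartan} we may take $\theta=\prod\lambda(z_\lambda)$, where $z_\lambda$ is an equation of $E_\lambda$.

More generally, consider a $V$-scheme $X$ and a $\Gamma$-equivariant family $(D_\lambda)_{\lambda\in\Xi}$ of effective Cartier divisors on $X_{V'}$. A \emph{modification of type} $(D_\lambda)$ is a bundle $\cE$ on $X$ together with a section $w$ outside the images of the $D_\lambda$, such that \'etale locally on $X_{V'}$
\[
w=e'\cdot\prod\lambda(z_\lambda)\cdot b.
\]
Here $e'$ is a section of $\cE$, $b$ is a point of $\bG$, and $z_\lambda$ is an equation of $D_\lambda$. By equivariance, it suffices to check this near one point of each $\Gamma$-orbit. Modifications have no non-trivial automorphisms, so their isomorphism classes form an \'etale sheaf.

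\medskip\noindent
{\it Step 2: adding an ample divisor over which $\bG$ splits.}
Embed $\cX$ in a projective space over $V$. Choose a hyperplane section $Y'\subset\cX'$ which is finite over $V$, misses $\sigma_0$ and $\sigma_1$, and is disjoint from its other $\Gamma$-conjugates. This is possible. Over the algebraic closure of a residue field of $V$, the conjugates of a linear form are independent linear forms. So on each closed fibre the conditions define a non-empty open subset of an affine space over an infinite field.

The divisor $Y'$ maps isomorphically onto an ample divisor $Y\subset\cX$. Choose $N$ so large that the divisors
\[
D_\lambda=E_\lambda+N\,Y_{V'}
\]
satisfy $H^1(\cX',\cO(D_\lambda))=0$. Put $\nu=N\sum_{\lambda\in\Xi}\lambda$.

Let $U\subset\cX'$ be an affine neighbourhood of $Y'$, missing the other conjugates, on which \eqref{cartan} holds and $Y'$ has an equation $\eta$. It is a Nisnevich neighbourhood of $Y$ in $\cX$. Glue a bundle $\cE$ on $\cX$ with a section $e$ outside $Y$ and a section $e'$ over $U$, by the rule
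\[
e=e'\,\nu(\eta)\,a^{-1}.
\]
Put $w=ey$. Over $U$ we have $w=e'\nu(\eta)\theta b$. So $(\cE,w)$ is a modification of type $(D_\lambda)$.

\medskip\noindent
{\it Step 3: deforming the model.}
We lift the blow-ups one at a time, starting from $\Pro^1_{V[[s]]}$. Suppose that the next centre is the closed point $c$. The complete local ring at $c$ of the lift constructed so far is regular, with parameters $s,z_1,z_2$. We can arrange that $\pi\notin(z_1,z_2)$ by adding powers of $s$ first to $z_2$ and then to $z_1$, because a non-zero element of a regular local ring has only finitely many prime factors.

The quotient by $(z_1,z_2)$ is a complete discrete valuation ring with uniformizer $s$. It is finite over $V[[s]]$, and it defines a closed subscheme which reduces to $c$ modulo $s$. Blow up this subscheme. The blow-up commutes with reduction modulo $s$, as $z_1,z_2,s$ is a regular sequence. The image of the centre in $\Spec V[[s]]$ is a curve not contained in $\{\pi=0\}$, so it misses $\Spec W$.

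We obtain a flat projective $V[[s]]$-scheme $\widetilde\cX$ with
\[
\widetilde\cX/(s)=\cX,\qquad\widetilde\cX_W=\Pro^1_W.
\]
Put $\cX_n=\widetilde\cX/(s^{n+1})$. The sections $\sigma_i$ lie in the smooth locus, since $\cX$ is regular. So they lift to sections $\tilde\sigma_i$.

The obstructions to lifting an effective Cartier divisor $D$ lie in $H^1(D,\cO_D(D))$. This group vanishes for $Y$, which is affine, and for the $D_\lambda$, by the choice of $N$. Using Grothendieck's existence theorem we get lifts $\widetilde Y$ and $\widetilde D_\lambda$. To keep the family equivariant, lift one $D_\lambda$ in each orbit over the ring of invariants of the stabilizer of $\lambda$ in $V'$, and take conjugates. Let $\widetilde D$ be the divisor on $\widetilde\cX$ whose pull-back to $V'$ is $\widetilde Y_{V'}+\sum\widetilde D_\lambda$. It misses $\tilde\sigma_0$ and $\tilde\sigma_1$, because it does so modulo $s$.

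\medskip\noindent
{\it Step 4: deforming the modification.}
We claim that $(\cE,w)$ lifts to a compatible system of modifications $(\cE_n,w_n)$ of type $(\widetilde D_\lambda)$ on the schemes $\cX_n$.

Suppose that $(\cE_n,w_n)$ is given. Locally it lifts, since $b$ lifts. The kernel $\fg\otimes\cO_\cX$ of the reduction map $\bG(\cO_{\cX_{n+1}})\to\bG(\cO_{\cX_n})$ acts on the sheaf of lifts, by right multiplication on the section. Two elements $b,b'$ define isomorphic modifications exactly when $b'b^{-1}\in\cK$. So Lemma \ref{stab} shows that the action is locally transitive. The stabilizer of a lift is the coherent subsheaf
\[
\mathfrak k=\Bigl\{\xi\in\fg\otimes\cO_\cX\ :\ \operatorname{Ad}\Bigl(\prod\lambda(z_\lambda)\cdot b\Bigr)\xi\ \text{ is regular}\Bigr\}.
\]
Thus the lifts form a torsor under $(\fg\otimes\cO_\cX)/\mathfrak k$. This sheaf has no $H^1$, because $H^1(\cX,\cO)=0$ and $H^2(\cX,\mathfrak k)=0$. The claim follows.

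\medskip\noindent
{\it Step 5: recovering a rational curve.}
Let $U_n$ be the affine open subscheme of $\cX_n\otimes_VV'$ lifting $U$. Choose compatible lifts $e'_n\in\cE_n(U_n)$ of $e'$, and compatible equations $\eta_n$ of $\widetilde Y$ on $U_n$ lifting $\eta$. Let $\cE'_n$ be the bundle which equals $\cE_n$ outside $\widetilde Y$ and has $e'_n\nu(\eta_n)$ as a section over $U_n$. Then $e$ is a global section of $\cE'_0$. Since $H^1(\cX,\cO)=0$, it lifts to compatible global sections $e_n$ of the $\cE'_n$.

Define $y_n\in\bG(\cX_n-\widetilde D)$ by $w_n=e_ny_n$. These are compatible lifts of $y$. \'Etale locally, $y_n$ is a product of regular points of $\bG$, of the element $\prod\lambda(z_\lambda)$ and, near $Y$, of $\nu(\eta_n)^{-1}$. Fix a closed embedding $\bG\subset\mathbf{SL}_m$. Then the entries of $y_n$ are sections of $\cO(M\widetilde D)$, with $M$ independent of $n$. By the theorem on formal functions, the $y_n$ come from an element $\tilde y\in\bG(\widetilde\cX-\widetilde D)$.

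The element $\tilde y(\tilde\sigma_1)\tilde y(\tilde\sigma_0)^{-1}\in\bG(V[[s]])$ equals $x$ at $s=0$. It lies in $\cR\bG(W)$, because $\widetilde\cX_W=\Pro^1_W$.
\end{proof}

\section{Proof of Theorem \ref{Req}}\label{proofReq}

If $R$ contains a field, apply Proposition \ref{rel} with the prime field as the base. Otherwise $K$ has characteristic zero, and the same proposition allows us to replace $R$ by $R^\flat$. So it remains to treat a semi-local principal ideal domain $V$ of characteristic zero which is not a field. Let $\pi$ and $W$ be as in Section \ref{deform}. The ring $V[[s]]$ is flat over $V$ with geometrically regular fibres, and $V[[s]]^\flat=W$. So Proposition \ref{rel} applies to it.

\medskip\noindent
{\it Surjectivity.} Let $g\in\bG(K)$. Over the $\pi$-adic completion $\hat V$ write $g=a\lambda(\pi)b$, as in (F4). The element $z=\pi-s$ of $V[[s]]$ is horizontal, and the $z$-adic completion of $V[[s]]$ is $\hat V[[s]]$. Glue a bundle over $V[[s]]$ with a section $w$ over $V[[s]]_z$ and a section $\hat e$ over $\hat V[[s]]$, by the rule $w=\hat e\,a\lambda(z)b$.

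Modulo $s$, the sections $wg^{-1}$ and $\hat e$ glue to a section over $V$. Lift it to a section $e$ over $V[[s]]$, and write $w=eg'$. Then $g'\in\bG(V[[s]]_z)$ equals $g$ at $s=0$. Apply Proposition \ref{rel}(a) to $g'$ and put $s=0$. We get $g\in\bG(V)\cdot\cR\bG(K)$.

\medskip\noindent
{\it Injectivity.} Let $x\in\bG(V)\cap\cR\bG(K)$. Suppose first that the residue fields of $V$ are infinite. By Proposition \ref{rel}(b), the lift of $x$ given by Proposition \ref{lift} lies in $\cR\bG(V[[s]])$. Putting $s=0$, we get $x\in\cR\bG(V)$.

In general, the ring $(V[t]_0)^\flat$ is a semi-local principal ideal domain with infinite residue fields. So $x$ is $\cR$-trivial over it. By Proposition \ref{rel}(b), $x\in\cR\bG(V[t]_0)$. It remains to put $t=0$. \qed

\section{Purity}

Let $R$ be an unramified regular semi-local domain and $\bG$ a reductive $R$-group scheme. We first recall the residue maps.

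The kernel $\mathbf Z$ of $\bG^{sc}\times\operatorname{rad}\bG\to\bG$ is finite of multiplicative type. Embed it in a quasi-trivial torus $\bQ$, and put $\bG'=(\bG^{sc}\times\operatorname{rad}\bG\times\bQ)/\mathbf Z$. This is a central extension of $\bG$ by $\bQ$ with derived group $\bG^{sc}$. Points of $\bG$ over semi-local rings, and cocharacters of $\bG$ over fields, lift to $\bG'$. Let $\alpha:\bG'\to\bC=\bG'/\bG^{sc}$ be the projection. The algebraic fundamental group of $\bG$ is the \'etale sheaf $\pi_1(\bG)=X_*(\bC)/X_*(\bQ)$.

For a height one prime $\fp$, the map $\ord_\fp\circ\,\alpha$ induces a homomorphism
\[
\partial_\fp:\bG(\hat K_\fp)\to\pi_1(\bG)(k(\fp)).
\]
It kills $\bG(\hat R_\fp)$, and for a uniformizer $\pi$ it sends $\lambda(\pi)$ to the class of $\lambda$. By (F4) these properties determine $\partial_\fp$, so it is functorial in $\bG$. Its image $\Lambda_\fp(\bG)$ is the set of classes of cocharacters of $\bG_{k(\fp)}$.

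\begin{prop}\label{pur}
The homomorphism $\partial=(\partial_\fp):\bG(K)\to\bigoplus_\fp\Lambda_\fp(\bG)$ is surjective, with kernel $\bG(R)\cdot\bG(K)^+$. Moreover, $\bG(R)\cap\bG(K)^+=\bG(R)^+$.
\end{prop}

\begin{proof}
The morphism $\bG^{sc}\to\bG$ is finite and $R$ is normal. So a $K$-point of $\bG^{sc}$ whose image lies in $\bG(R)$ is an $R$-point. The last assertion therefore follows from Theorem \ref{Req} for $\bG^{sc}$.

\medskip\noindent
{\it Claim 1.} The kernel of $\partial$ is $\bG(R)\cdot\bG(K)^+$.

One inclusion is clear. Let $\partial g=0$ and lift $g$ to $g'\in\bG'(K)$. The divisor of $\alpha(g')$ has coefficients in $X_*(\bQ)$. By (F5) we can change $g'$ by an element of $\bQ(K)$ so that $\alpha(g')\in\bC(R)$. The fibre of $\alpha$ over this point is a principal $\bG^{sc}$-bundle with a $K$-point. By (F1), $g'\in\bG'(R)\cdot\bG^{sc}(K)$. Theorem \ref{Req} for $\bG^{sc}$ now proves Claim 1.

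\medskip
For the surjectivity we may assume that $\bG=\bG'$, so that $\partial_\fp=\ord_\fp\circ\,\alpha$.

\medskip\noindent
{\it Claim 2.} The residues of an element of $\bG(K)$ can be prescribed at any finite set of height one primes.

Let elements $g_\fp\in\bG(\hat K_\fp)$ be given at these primes. They glue a generically trivial bundle over the semi-localization of $R$ at the set. It is trivial by (F1). Hence some $g\in\bG(K)$ lies in all the sets $\bG(\hat R_\fp)g_\fp$. This proves Claim 2.

\medskip
Applying Claim 2 to the non-zero primes $\fq_\fm$, we are reduced to the following.

\medskip\noindent
{\it Claim 3.} Let $\fp=(f)$ with $f$ horizontal, and let $\lambda\in\Lambda_\fp(\bG)$. Then $\lambda[\fp]$ lies in the image of $\partial$.

By the proof of Claim 2 there is $g\in\bG(R^\flat)$ with $\partial_\fp g=\lambda$. Thus $g\in\bG(R_{ff'})$ for some horizontal $f'$ prime to $f$. By (F5) we can write $\alpha(g)=cc'$, where $c\in\bC(R_f)$ has divisor $\lambda[\fp]$ and $c'\in\bC(R_{f'})$.

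Apply Lemma \ref{arc} to $ff'$, descending all these data. The elements $\tilde f$ and $\tilde f'$ are coprime in $R\{s\}$, since they are coprime modulo $s$. Theorem \ref{fact} for the group $\bG\times\bC$ gives
\[
\tilde g=u\,r(t),\qquad\tilde c=v\,\rho(t),
\]
where $u,v$ are points over $R\{s\}$ and $r,\rho$ are regular along $\infty$.

Let $\delta$ be the part of the divisor of $\rho$ on $\Pro^1_R$ formed by the components which meet the zero section. It misses $\infty$. Neither the zero section nor the section $1$ is a component of it. Let $Z$ be a component of $\delta$, and choose a height one prime of $R\{s\}$ above it. This prime divides $\tilde f$, so $\tilde c'$ is regular there. Consequently $\ord_Z\rho=\ord_Z\alpha(r)$.

On the affine line $\Pro^1_K-\{1\}$, modify the trivial bundle by $r$ at the points of $\delta_K$. The result is trivial by (F6). So there is $r'\in\bG(K(t))$ which is regular outside $\delta_K\cup\{1\}$ and lies in $\bG(\cO_z)\,r$ at each point $z$ of $\delta_K$. Multiplying on the left by a constant, we may assume that $r'(\infty)=1$.

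On $\Pro^1_R-\{1\}$, the divisor of $\alpha(r')$ is the sum of $\delta$ and of the pull-back of a divisor on $\Spec R$. Restriction to $\infty$ shows that the second summand is zero. Hence $\alpha(r')\rho^{-1}$ is regular along the zero section. Therefore $\alpha(r'(0))$, $\rho(0)$ and $c$ have the same divisor on $\Spec R$. That is, $\partial(r'(0))=\lambda[\fp]$. Claim 3 and the proposition are proved.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

Proposition \ref{pur} for the ring $R_\fp$ shows that $\partial_\fp$ maps $\bH(K)$ onto $\Lambda_\fp(\bH)$ with kernel $\bH(R_\fp)\bH(K)^+$. So the summand indexed by $\fp$ in \eqref{seq} is the abelian group
\[
\Lambda_\fp(\bH)/\mu_*\Lambda_\fp(\bG).
\]
The surjectivity of $\partial$ for $\bH$ gives the exactness at the right-hand term.

Suppose that $h\in\bH(K)$ has zero image in the direct sum. The surjectivity of $\partial$ for $\bG$ gives $g\in\bG(K)$ with $\partial h=\partial\mu(g)$. Then $h\mu(g)^{-1}\in\bH(R)\bH(K)^+$, so the class of $h$ comes from $\cF(R)$. This is the exactness at the middle term.

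It remains to prove the injectivity. Let $x\in\bH(R)$ lie in $\bH(K)^+\mu(g)$ for some $g\in\bG(K)$. We must show that $x\in\bH(R)^+\mu(\bG(R))$. Replacing $\bG$ by $\bG'$, we may assume that $\pi_1(\bG)=X_*(\bC)$, where $\bC=\bG/\bG^{sc}$.

Let $\bC_1\to\bC$ be the morphism of tori for which $X_*(\bC_1)$ is the kernel of $\mu_*:X_*(\bC)\to\pi_1(\bH)$. Put $\bG_1=\bG\times_\bC\bC_1$. This is a reductive group scheme with derived group $\bG^{sc}$, and $\pi_1(\bG_1)=X_*(\bC_1)$. The morphism $\bG_1\to\bH$ is zero on fundamental groups, so over $K$ it factors through $\bH^{sc}$. Hence the images of $\cR\bG_1(K)$ and of $\bG(K)^+$ in $\bH(K)$ lie in $\bH(K)^+$.

Since $\partial\mu(g)=\partial x=0$, each $\partial_\fp g$ is the class of a cocharacter of $\bG_{k(\fp)}$ which lifts to $\bG_1$. So Proposition \ref{pur} gives $g_1\in\bG_1(K)$ with $\partial g_1=\partial g$. By Theorem \ref{Req} we may multiply $g_1$ by an element of $\bG_1(R)$ and assume that $g_1\in\cR\bG_1(K)$.

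Let $\bar g_1$ be the image of $g_1$ in $\bG(K)$. Proposition \ref{pur} gives $g\in\bar g_1\,\bG(K)^+g_0$ for some $g_0\in\bG(R)$. Therefore
\[
x\,\mu(g_0)^{-1}\in\bH(R)\cap\bH(K)^+=\bH(R)^+.
\]
This completes the proof of Theorem \ref{main}. \qed

\end{document}
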